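\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\CL}{\mathcal L}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CK}{\mathcal K}
\newcommand{\oG}{\overline G}
\newcommand{\oW}{\overline W}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Uniqueness in the large for steady Boltzmann solutions]{Uniqueness in the large and unconditional Fourier law for the steady Boltzmann equation between two heated plates}
\author{Claude}
\date{Autonomous unpublished manuscript}

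\begin{abstract}
This paper proves that a Boltzmann gas of hard spheres between two resting, diffusely reflecting plates with arbitrary temperatures has exactly one steady state when the Knudsen number is small. Uniqueness holds among all nonnegative planar solutions with a polynomial velocity tail. No symmetry, closeness to a Maxwellian, or bound on the size of the solution is assumed. Consequently every steady state obeys the nonlinear Fourier law. For a small temperature gap, uniqueness holds at every Knudsen number. A scale invariant inequality between entropy flux and entropy production forces an arbitrary solution into a neighbourhood of local Maxwellians in a polynomially weighted norm. There we conclude by applying Caflisch's decomposition to the microscopic part of a macro-micro decomposition.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Steady heat transfer through a gas of hard spheres between two parallel plates at rest is governed by
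\begin{equation}\label{BE}
v_1\pa_xF=\frac1\ep Q(F,F),\qquad \int_0^1\!\!\int_{\R^3}F\,dvdx=1.
\end{equation}
Here $F(x,v)\ge0$ is the density of particles with position $x\in[0,1]$ and velocity $v\in\R^3$, and $\ep>0$ is the Knudsen number. The plates have temperatures $\theta_0,\theta_1>0$ and reflect diffusely. With $\gamma_0=\{v_1>0\}$ and $\gamma_1=\{v_1<0\}$, this means
\begin{equation}\label{BC}
F(i,v)=\frac{e^{-|v|^2/2\theta_i}}{2\pi\theta_i^2}\int_{\gamma_{1-i}}|v_{*1}|F(i,v_*)\,dv_*,\qquad v\in\gamma_i,\quad i=0,1.
\end{equation}
The collision operator is $Q(G,F)=Q^+(G,F)-\nu[G]F$, where
\[
Q^+(G,F)=\frac12\int_{\R^3}\!\int_{\mathbb S^2}|v-v_*|G(v_*')F(v')\,d\sigma dv_*,\qquad
\nu[G]=2\pi\int_{\R^3}|v-v_*|G(v_*)\,dv_*,
\]
and $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. Write $\jb v=(1+|v|^2)^{1/2}$. By a \emph{solution} we mean a nonnegative $F$ with $\jb v^8F\in L^\infty$ which, for almost every $v$, is absolutely continuous in $x$ and satisfies \eqref{BE} and \eqref{BC}. Nothing is assumed on the size of this norm or on its dependence on $\ep$.

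Let $M_{[\rho,u,\theta]}=\rho(2\pi\theta)^{-3/2}e^{-|v-u|^2/2\theta}$. The Chapman--Enskog expansion predicts that $F\to M_{[\bar p/\bar\theta,0,\bar\theta]}$ as $\ep\to0$, with a constant heat flux given by Fourier's law with conductivity $\ep\kappa_0\sqrt{\bar\theta}$. This leads to
\begin{equation}\label{profile}
\bar\theta(x)=\big\{(1-x)\theta_0^{3/2}+x\theta_1^{3/2}\big\}^{2/3},\qquad
\bar p=\tfrac13\big(\theta_0+\sqrt{\theta_0\theta_1}+\theta_1\big).
\end{equation}

Earlier results are of two kinds. The first kind constructs a particular solution by perturbation. Esposito, Lebowitz and Marra \cite{ELM1,ELM2} obtained slab solutions with the expected fluid limit for a small temperature gap, and \cite{DLYZ} justified the temperature jump at the plates. Bounded domains with nearly constant wall temperature are treated in \cite{EGKM1,EGKM2,EGMW}; see \cite{CZ,Me} for recent work on non-isothermal walls. Such arguments give uniqueness only near the reference state. The second kind, due to Arkeryd and Nouri \cite{AN}, produces $L^1$ solutions for large data by compactness, without uniqueness or a fluid limit. We refer to \cite{AGK,EM} for surveys.

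This leaves two basic questions. Is the steady state unique, and does \emph{every} steady state obey Fourier's law? For $\theta_0=\theta_1$ the $H$-theorem answers both. For $\theta_0\ne\theta_1$ they have, to our knowledge, remained open even when the gap is small. The obstruction is stressed in the literature review of \cite{EGMW}: a steady solution inherits no bounds from initial data, and only its entropy production is controlled. One has to rule out, for instance, an extremely hot core, a thin cold layer of very high density, or a spontaneous shear flow.

We answer both questions affirmatively for arbitrary $\theta_0,\theta_1$ and small $\ep$. We also prove uniqueness for a small gap and every $\ep$.

The starting point is the idea of Duan and Li \cite{DL}, developed for the time-dependent Euler limit. They insert Caflisch's decomposition \cite{Caf} into the macro-micro decomposition \cite{LYY}, so that a solution is written as
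\begin{equation}\label{idea}
M+\oG+g_1+\sqrt\mu\,g_2 .
\end{equation}
Here $M$ is a local Maxwellian determined by the solution, $\oG$ is a Chapman--Enskog correction, $\mu$ is a fixed Maxwellian, and $g_1$ has only a polynomial tail. A steady version of \eqref{idea} gives uniqueness in a polynomially weighted neighbourhood of slowly varying local Maxwellians, whose radius does not shrink with $\ep$. Such a neighbourhood is large enough to be reached by nonlinear a priori estimates. We reach it through a new functional inequality, Theorem \ref{thm3}.

Several other tools are borrowed. The smallness of the gain term at large velocities in polynomial weights comes from \cite{AEP}, and Caflisch's decomposition was used for steady slab problems in \cite{ELM1,DLY}. The energy estimate under flux constraints follows the Milne theory of \cite{BCN}. The entropy inequality at the walls is that of \cite{DG}. A mass-type space variable and the use of entropy production to control small normal velocities appear in \cite{AN}.

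Section \ref{sec2} sets up the decompositions and states the theorems, and Section \ref{sec3} collects collision estimates. Sections \ref{sec4} and \ref{sec5} contain the non-perturbative part of the proof, and Sections \ref{sec6} and \ref{sec7} the perturbative part. They are combined in Section \ref{sec8}.

\section{Main results}\label{sec2}

\subsection{Macro-micro decomposition}
Let $F$ be a solution and write $\rho_F=\int F\,dv$. The fluxes $\int v_1(1,v,|v|^2)F\,dv$ do not depend on $x$, and the first one vanishes by \eqref{BC}. The constant $p=\int v_1^2F\,dv$ is positive, so the continuous function $\rho_F$ is positive. Put
\[
\ell=1/\ep,\qquad s=\ell\int_0^x\rho_F\,dx',\qquad s_0=0,\quad s_1=\ell,\qquad f(s,v)=F(x,v)/p.
\]
Then, with unknown constants $\beta_i\geq0$,
\begin{equation}\label{NP}
v_1\pa_sf=\frac{Q(f,f)}{\rho_f},\quad \int v_1f\,dv=0,\quad\int v_1^2f\,dv=1,\quad
f(s_i)=\beta_iM_{[1/\theta_i,0,\theta_i]}\ \text{ on }\gamma_i.
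\end{equation}
The correspondence between solutions $F$ and $f$ is one-to-one, with inverse given by
\begin{equation}\label{back}
p=\ep\int_0^\ell\frac{ds}{\rho_f},\qquad x=\frac\ep p\int_0^s\frac{ds'}{\rho_f}.
\end{equation}

For a Maxwellian $M$ set $L_Mg=Q(M,g)+Q(g,M)$. With $\mu=M_{[1,0,1]}$ and $\hat A(v)=\frac12v_1(|v|^2-5)$, the viscosity and conductivity constants are
\[
\lambda_0=-\int v_1v_2L_\mu^{-1}(v_1v_2\mu)\,dv>0,\qquad \kappa_0=-\int\hat AL_\mu^{-1}(\hat A\mu)\,dv>0.
\]
We label the Maxwellians of unit pressure with $u=(0,u_2,u_3)$ by
\[
W=\Big(u_2,u_3,\frac{\kappa_0}{\lambda_0}\theta+\frac{|u|^2}2\Big),\qquad
M_W=M_{[1/\theta,u,\theta]},\qquad \CL_W=L_{\theta M_W},\qquad m(W)=\frac{\sqrt\theta}{\lambda_0}.
\]
The variable $W$ ranges over an open convex set $\mathcal O\subset\R^3$. The states with $u=0$ and $\theta=\theta_i$ are denoted by $W^i$.

Given a solution $f$ of \eqref{NP}, define a Lipschitz function $W(s)\in\mathcal O$ and a constant $J\in\R^3$ by
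\begin{equation}\label{match}
\int v_1^2(v_2,v_3,|v|^2)f\,dv=(u_2,u_3,5\theta+|u|^2),\qquad J=\int v_1\big(v_2,v_3,\tfrac12|v|^2\big)f\,dv.
\end{equation}
The first condition says that $f$ and $M_W$ share these three moments. We decompose
\begin{equation}\label{dec}
f=M_W+\oG_W[J]+h,\qquad \oG_W[J]=-m(W)\CL_W^{-1}\big(v_1J\cdot\pa_WM_W\big).
\end{equation}
By Lemma \ref{lemG} below, $\int v_1\phi h\,dv=0$ for all $\phi$ in
\[
\mathcal P=\{1,\ v_1,\ v_2,\ v_3,\ |v|^2,\ v_1v_2,\ v_1v_3,\ v_1|v|^2\}.
\]

\subsection{Macro and micro equations}
Define $\zeta(s)\in\R^3$ and $\al_i=(\beta_i-1,\hat\al_i)\in\R^4$ through the macroscopic system
\begin{equation}\label{macro}
W'=-m(W)J+\zeta,\qquad W(s_i)=W^i-\hat\al_i.
\end{equation}
For $f=M_W+G$ we have
\[
\frac{Q(f,f)}{\rho_f}=\CL_WG+\mathcal R(W,G),\qquad \mathcal R(W,G)=\frac{Q(G,G)-\rho_G\CL_WG}{\theta^{-1}+\rho_G}.
\]
Let $\Psi_W=(M_W,\pa_WM_W)$, whose components form a basis of the span of $\{1,v_2,v_3,|v|^2\}M_W$. Then \eqref{NP} is equivalent to \eqref{macro} coupled with
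\begin{equation}\label{LP}
\left\{\begin{aligned}
&v_1\pa_sh-\CL_Wh+v_1\zeta\cdot\pa_WM_W=S,\\
&\textstyle\int v_1\phi h\,dv=0\ \ (\phi\in\mathcal P),\qquad h(s_i)=\al_i\cdot\Psi_{W(s_i)}+b_i\ \text{ on }\gamma_i,
\end{aligned}\right.
\end{equation}
where
\begin{equation}\label{Sb}
\begin{aligned}
S&=\mathcal R(W,\oG_W[J]+h)-v_1\big(\zeta-m(W)J\big)\cdot\pa_W\oG_W[J],\\
b_i&=\beta_iM_{W^i}-M_{W(s_i)}-\al_i\cdot\Psi_{W(s_i)}-\oG_{W(s_i)}[J].
\end{aligned}
\end{equation}

\subsection{Caflisch's decomposition of the remainder}
We regard \eqref{LP} as a linear problem for $(h,\zeta,\al)$, where $\al=(\al_0,\al_1)$. Freeze $W$, write $M=M_W$, and let $\chi$ be the indicator of $\{|v|\le R\}$. Following \cite{DL}, put $\CL_D=\CL_W-A\chi$ with $A,R$ large. Set $\mathsf Lg=-M^{-1/2}\CL_W(\sqrt Mg)$, and split $h=g_1+\sqrt Mg_2$ according to
\begin{align}
v_1\pa_sg_1-\CL_Dg_1&=S,& g_1(s_i)&=b_i\ \text{ on }\gamma_i,\label{g1}\\
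v_1\pa_sg_2+\mathsf Lg_2&=M^{-1/2}\big(A\chi g_1-v_1\zeta\cdot\pa_WM_W\big),& g_2(s_i)&=M^{-1/2}\al_i\cdot\Psi_W\ \text{ on }\gamma_i.\label{g2}
\end{align}

\subsection{Notations}
For functions of $v$ we write $|g|_k=\operatorname{ess\,sup}\jb v^k|g|$ and $|g|_\nu^2=\int\jb vg^2dv$, and $(\cdot,\cdot)$ is the $L^2_v$ inner product. For functions of $(s,v)$, $\|g\|_k=\operatorname{ess\,sup}_s|g(s)|_k$. We put $w=\jb v^{-8}$. A set of Maxwellians is called compact if its parameters form a compact subset of $(0,\infty)\times\R^3\times(0,\infty)$. The wall temperatures lie in a fixed interval $[\Theta^{-1},\Theta]$. Constants $c,C$ may depend on $\Theta$ and on given compact sets. Unless stated otherwise, they depend neither on $\ep$ nor on the solution.

The measure $d\Lambda=\frac12|v-v_*|d\sigma dv_*dv$ is invariant under $(v,v_*,\sigma)\mapsto(v',v'_*,\frac{v-v_*}{|v-v_*|})$. With the usual abbreviations $f_*,f',f'_*$, define
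\begin{gather*}
N(f)=\int ff_*\,d\Lambda,\qquad D(f)=\frac14\int(ff_*-f'f_*')\log\frac{ff_*}{f'f'_*}\,d\Lambda,\\
\mathcal H(f)=\frac12\iint(v-v_*)ff_*\log\frac f{f_*}\,dvdv_*.
\end{gather*}
If $\jb vf\log f\in L^1$ and $u_f$ is the mean velocity of $f$, then $\mathcal H(f)=\rho_f\int(v-u_f)f\log f\,dv$. We shall often use
\begin{equation}\label{hell}
\int\big(\sqrt{ff_*}-\sqrt{f'f_*'}\big)^2d\Lambda\le D(f).
\end{equation}

\subsection{Main theorems}

\begin{theorem}\label{thm1}
For every $\Theta\ge1$ there are $\ep_0,C>0$ such that, for $\theta_0,\theta_1\in[\Theta^{-1},\Theta]$ and $0<\ep\le\ep_0$, the problem \eqref{BE}, \eqref{BC} has exactly one solution. It has zero bulk velocity and, with $\bar\theta,\bar p$ as in \eqref{profile},
\begin{equation}\label{mainest}
\sup_{0\le x\le1}\big|F(x)-M_{[\bar p/\bar\theta(x),0,\bar\theta(x)]}\big|_8\le C\ep,\qquad
\Big|\frac12\int v_1|v|^2F\,dv+\ep\kappa_0\sqrt{\bar\theta}\,\pa_x\bar\theta\Big|\le C\ep^2.
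\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
There is $\delta_0>0$ such that, if $|\theta_1/\theta_0-1|\le\delta_0$, then \eqref{BE}, \eqref{BC} has at most one solution for every $\ep>0$.
\end{theorem}

Both results rest on the following inequality.

\begin{theorem}\label{thm3}
There is an absolute constant $C$ such that every $f>0$ with $\jb vf\in L^1(\R^3)$ and $D(f)<\infty$ satisfies
\[
|\mathcal H(f)|\le C\big\{\sqrt{N(f)D(f)}+D(f)\big\}.
\]
\end{theorem}

\begin{remark}
The point of Theorem \ref{thm1} is uniqueness, and with it the validity of \eqref{mainest} for every solution. Existence is a by-product of the fixed point argument, and we include it to make the statement complete.
\end{remark}

\begin{remark}
For hard spheres the relative entropy is not bounded linearly by $D(f)$ \cite{BC}, and the almost linear bounds of \cite{Vi} need moments, regularity and lower bounds. None of these is available uniformly for a steady solution. Theorem \ref{thm3} controls only the entropy flux, but its constant does not depend on $f$.
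\end{remark}

\begin{remark}
The constants $\ep_0,\delta_0$ come from compactness arguments and are not explicit. We make no claim about unbounded weak solutions, moving plates, or a large gap combined with $\ep>\ep_0$.
\end{remark}

\subsection{Strategies of the proof}
Let $q$ be the constant energy flux. The entropy flux increases across the slab and stays between $q/\theta_0$ and $q/\theta_1$. At \emph{every point} its size is therefore at least a fixed multiple of the \emph{total} entropy production $\Sigma$. Theorem \ref{thm3} turns this into a lower bound for the local entropy production. This gives a Harnack inequality for $\int|v_1|f\,dv$ and the bound $\Sigma\le C\ep$, with no information on higher moments.

It follows that $f$ is uniformly close to a local Maxwellian in $L^1(|v_1|dv)$. A bound on a marginal of $Q^+$ removes the factor $|v_1|$. A bound on $Q^+$ that is linear in $|f|_8$ then gives closeness in $|\cdot|_8$.

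Closeness in the symmetrizing norm $L^2(M_W^{-1}dv)$ cannot be expected. Fast particles from the hot plate cross the slab with positive probability, so this norm is infinite wherever the local temperature is less than half that of the hot plate. This is why we use \eqref{g1} and \eqref{g2}. The constraints in \eqref{LP} make $\mathsf L$ coercive, so the linear estimate loses no power of $\ep$, and every solution is a fixed point of the same contraction.

\section{Preliminaries}\label{sec3}

Write $L_M=K_M-\nu[M]$ with $K_Mg=2Q^+(M,g)-M\nu[g]$. We use the following classical facts \cite{CIP,Gl} on $\mathsf L=-M^{-1/2}L_M\sqrt M=\nu-\mathsf K$. By translation and scaling they hold uniformly on compact sets of Maxwellians. First, $c\jb v\le\nu\le C\jb v$. Second, $\mathsf L$ is self-adjoint with null space $\mathcal N=\operatorname{span}\{1,v,|v|^2\}\sqrt M$. Finally, if $\mathbf P$ is the orthogonal projection on $\mathcal N$, then
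\begin{equation}\label{grad}
(\mathsf Lg,g)\ge c|(I-\mathbf P)g|_\nu^2,\qquad |\mathsf Kg|_{L^2}+|\mathsf Kg|_0\le C|g|_{L^2},\qquad |\mathsf Kg|_{k+1}\le C_k|g|_k\quad(k\ge0).
\end{equation}

Let $E_{v,y}$ be the plane through $v$ orthogonal to $y-v$. Carleman's representation states that for $\varphi\ge0$,
\begin{equation}\label{carl}
\frac12\iint|v-v_*|\varphi(v',v_*')\,d\sigma dv_*=2\int_{\R^3}\frac{dy}{|y-v|}\int_{E_{v,y}}\varphi(y,z)\,dz.
\end{equation}
The left side is unchanged when the two arguments of $\varphi$ are exchanged. In particular $Q^+$ is symmetric.

If $v_1\pa_sg+ag=H$ with $a(s,v)>0$, then for $v_1>0$
\begin{equation}\label{avg}
g(s)=e^{-\int_0^sa/v_1}g(0)+\int_0^s\frac{a(s')}{v_1}e^{-\int_{s'}^sa/v_1}\,\frac{H(s')}{a(s')}\,ds',
\end{equation}
and symmetrically for $v_1<0$. Thus $g$ is an average of its inflow value and of the upstream values of $H/a$.

\begin{lemma}\label{lemQ}
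{\rm(i)} $|Q^+(f,f)|_7\le C|f|_8|f|_{L^1}$, and $|Q^+(f,g)|_7+|\nu[f]g|_7\le C|f|_8|g|_8$.

{\rm(ii)} For $M$ in a compact set there are $R,C$ such that
\begin{gather}
2Q^+(M,w)+M\nu[w]\le\tfrac34\nu[M]w\qquad\text{for }|v|\ge R,\label{tail}\\
|K_Mg|_0\le C\big(t|g|_8+t^{-1}|g|_{L^1}\big)\qquad\text{for }0<t<1.\label{core}
\end{gather}

{\rm(iii)} If $f\ge0$, then $\int Q^+(f,f)\,dv_2dv_3\le2\pi\rho_f^2$ for almost every $v_1$.
\end{lemma}

\begin{proof}
(i) We may assume $f\ge0$ and use \eqref{carl}. The integral of $w(z)$ over the part of any plane where $\jb z\ge\jb v/2$ is at most $C\jb v^{-6}$.

Consider first the collisions with $\jb y,\jb z\ge\jb v/2$. By symmetry we may assume $|z-v|\le|y-v|$. The integral of $f(z)$ is then at most
\[
C|f|_8\min\{\jb v^{-8}|y-v|^2,\jb v^{-6}\}\le C|f|_8\jb v^{-7}|y-v|.
\]
For the other collisions we may assume $\jb y<\jb v/2$. Then $|y-v|\ge\jb v/2$, and $\jb z\ge\jb v/2$ because $|y|^2+|z|^2\ge|v|^2$. So the last bound holds again. Integrating in $y$ gives the first estimate. The second follows by applying the first to $w$.

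(ii) Let $r$ be the distance from the origin to $E_{v,y}$. Then
\[
Q^+(M,w)=\frac{2\pi}3\int\frac{M(y)}{|y-v|}\jb r^{-6}dy.
\]
As $|v|\to\infty$, both $r$ and $|y-v|$ equal $(1+o(1))|v|$ for $|y|\le|v|^{1/2}$, and the remaining $y$ contribute $O(e^{-c|v|})$. Since $\nu[M]=(2\pi\rho_M+o(1))|v|$, the left side of \eqref{tail} is $(\frac23+o(1))\nu[M]w$.

Next, \eqref{carl} gives $|K_Mg(v)|\le C\int(|y-v|^{-1}+\jb y)|g(y)|dy$. Splitting at $|y-v|=t$ and at $|y|=1/t$ yields \eqref{core}.

(iii) For uniformly distributed $\sigma$, the component $v_1'$ is uniform on an interval of length $|v-v_*|$. Hence, for $\varphi\ge0$,
\[
\int Q^+(f,f)\varphi(v_1)\,dv=\int ff_*\varphi(v_1')\,d\Lambda\le2\pi\rho_f^2\int_\R\varphi.\qedhere
\]
\end{proof}

\begin{lemma}\label{lemD}
Let $\CK\subset\mathcal O$ be compact. There are $A,R,C$ such that the following holds for constant $W\in\CK$, every $\ell>0$, and each weight $\varpi\in\{w,\,w\sqrt{M_W}\}$. If $|S|\le B\jb v\varpi$ and $|b_i|\le B\varpi$, then \eqref{g1} has a unique solution with $g_1/\varpi$ bounded, and $|g_1|\le CB\varpi$. The same holds for the equation $\CL_Dg_1=S$ without the variable $s$.
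\end{lemma}

\begin{proof}
Write $\CL_W=K-\nu$. By \eqref{tail}, Lemma \ref{lemQ}(i) and \eqref{grad}, we can choose $R$ and then $A$ so that $|g|\le\varpi$ implies $|Kg|\le\frac34(\nu+A\chi)\varpi$. Formula \eqref{avg}, with $a=\nu+A\chi$ and $H=Kg+S$, then defines a contraction for the norm $\sup|g|/\varpi$. So does $g\mapsto(Kg-S)/a$.
\end{proof}

\begin{lemma}\label{lemG}
The function $\oG_W[J]$ is linear in $J$, odd in $v_1$, and smooth in $W$ for the norm $|\cdot|_8$. It is orthogonal to $1,v,|v|^2$, and
\begin{equation}\label{flux}
\int v_1\big(v_2,v_3,\tfrac12|v|^2\big)\oG_W[J]\,dv=J.
\end{equation}
Moreover, for $W,\tilde W$ in a compact set and $t=|G|_8+|\tilde G|_8$ small,
\begin{equation}\label{Rlip}
|\mathcal R(W,G)-\mathcal R(\tilde W,\tilde G)|_7\le Ct\big(|G-\tilde G|_8+t|W-\tilde W|\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $Y_k$ be the space of $g$ with $|g|_k<\infty$ that are orthogonal to $1,v,|v|^2$. We claim that $\CL_W:Y_8\to Y_7$ is an isomorphism.

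Given $S\in Y_7$, let $g_1=\CL_D^{-1}S$. Then $A\chi g_1=\CL_Wg_1-S\in Y_7$. By \eqref{grad}, $\mathsf Lg_2=A\chi g_1/\sqrt{M_W}$ has a bounded solution. Thus $\CL_W(g_1+\sqrt{M_W}g_2)=S$, and subtracting an element of $\sqrt{M_W}\mathcal N$ gives a preimage in $Y_8$. If $\CL_Wg=0$ with $g\in Y_8$, then $\CL_Dg=-A\chi g$, so $|g|\le Cw\sqrt{M_W}$ by Lemma \ref{lemD}. Hence $g\in\sqrt{M_W}\mathcal N\cap Y_8=\{0\}$, and the claim follows.

By Lemma \ref{lemQ}(i), $\CL_W$ is smooth in $W$ in operator norm, and therefore so is its inverse. The same lemma gives \eqref{Rlip}.

Let $\dot u,\dot\theta$ be the derivatives of $u,\theta$ in the direction $J$, and put $\xi=(v-u)/\sqrt\theta$. Then
\[
v_1J\cdot\pa_WM_W=\big\{\xi_1\,\xi\cdot\dot u+\theta^{-1/2}\hat A(\xi)\dot\theta\big\}M_W .
\]
This function lies in $Y_7$ and is odd in $v_1$, so its preimage is odd. Since $\CL_W[g(\xi)]=\sqrt\theta(L_\mu g)(\xi)$, the three fluxes of the preimage are
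\[
-\theta^{-1/2}\big(\lambda_0\dot u_2,\ \lambda_0\dot u_3,\ \kappa_0\dot\theta+\lambda_0u\cdot\dot u\big)=-J/m(W).
\]
This proves \eqref{flux}.
\end{proof}

\section{Estimates on the entropy flux}\label{sec4}

In this section we prove Theorem \ref{thm3}. Under $f\mapsto af(b(\cdot-v_0))$, the functionals $N$, $D$ and $\mathcal H$ are all multiplied by $a^2b^{-7}$. We may therefore assume that $f$ is \emph{normalized}:
\[
\int f\,dv=1,\qquad\int vf\,dv=0,\qquad N(f)=N(\mu).
\]
Jensen's inequality then gives $2\pi\int|v|f\,dv\le N(\mu)$.

We use the relation between hard sphere collisions and the Strichartz norm. Let $T\varphi(t,x)=c_*\int e^{i(x\cdot v+t|v|^2)}\varphi(v)\,dv$ on $\R\times\R^3$. For a suitable $c_*>0$ and real $\varphi$ with $|\varphi|_\nu<\infty$, Plancherel's theorem gives
\begin{equation}\label{str}
N(\varphi^2)-\|T\varphi\|_{L^4}^4=\frac12\int(\varphi\varphi_*-\varphi'\varphi_*')^2d\Lambda\ge0.
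\end{equation}
For $\varphi\neq0$ this vanishes only if $\varphi$ is an isotropic Gaussian. This is the three-dimensional $L^4$ case of Carneiro's sharp inequality \cite{Car}; see also \cite{Fo}. The Strichartz estimate $\|T\varphi\|_{L^{10/3}}\le C|\varphi|_{L^2}$ \cite{St} and the trivial $L^\infty$ bound give the first inequality below, and \eqref{str} gives the second:
\begin{equation}\label{str2}
\|T\varphi\|_{L^4}^4\le C|\varphi|_{L^2}^{10/3}|\varphi|_{L^1}^{2/3},\qquad
\|T(\varphi\mathbf 1_{|v|>R})\|^4_{L^4}\le CR^{-1}|\varphi|_\nu^4.
\end{equation}
The next lemma follows the stability scheme of Bianchi and Egnell \cite{BE}.

\begin{lemma}\label{lemS}
{\rm(i)} If $f_n$ are normalized and $D(f_n)\to0$, then $|\sqrt{f_n}-\sqrt\mu|_\nu\to0$.

{\rm(ii)} There is $d_0\in(0,\frac12)$ such that, if $f$ is normalized and $D(f)\le d_0$, then $|\sqrt f-\sqrt M|_\nu^2\le CD(f)$ for some Maxwellian $M$ in a fixed compact set.
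\end{lemma}

\begin{proof}
(i) Along a subsequence, $\varphi_n=\sqrt{f_n}$ converges weakly for $|\cdot|_\nu$ to some $\varphi\ge0$. By \eqref{hell} and \eqref{str}, $\|T\varphi_n\|_{L^4}^4\to N(\mu)$. If $\varphi=0$, then $\varphi_n\ge0$ tends to zero in $L^1_{\rm loc}$, and \eqref{str2} gives $\|T\varphi_n\|_{L^4}\to0$. Hence $\varphi\ne0$.

Put $\psi_n=\varphi_n-\varphi$. For each $R$ we have $T(\psi_n\mathbf 1_{|v|\le R})\to0$ pointwise. By \eqref{str2}, $T\psi_n\to0$ locally in measure, and so almost everywhere along a subsequence. The Brezis--Lieb lemma \cite{BL} and \eqref{str} give
\[
\|T\varphi_n\|_{L^4}^4=\|T\varphi\|_{L^4}^4+\|T\psi_n\|_{L^4}^4+o(1)\le\|T\varphi\|_{L^4}^4+N(\psi_n^2)+o(1).
\]
The functions $v_*\mapsto\jb v^{-1}|v-v_*|\jb{v_*}^{-1/2}\varphi(v_*)$, indexed by $v\in\R^3$, form a precompact subset of $L^2$ by dominated convergence. Therefore $\sup_v\jb v^{-1}|\nu[\varphi\psi_n]|\to0$. Expanding $\varphi_n^2$ now gives
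\[
N(\varphi_n^2)=N(\varphi^2)+N(\psi_n^2)+2\int\nu[\varphi^2]\psi_n^2\,dv+o(1).
\]
Subtracting the last two displays, we find
\[
\big\{N(\varphi^2)-\|T\varphi\|_{L^4}^4\big\}+2\int\nu[\varphi^2]\psi_n^2\,dv\le o(1).
\]
Since $\varphi\neq0$, we have $\nu[\varphi^2]\ge c\jb v$. So $|\psi_n|_\nu\to0$, and $\varphi^2$ is a normalized Maxwellian, that is, $\varphi^2=\mu$.

(ii) Choose $M$ minimizing $|\sqrt f-\sqrt M|_{L^2}$ in a compact neighbourhood of $\mu$, and put $r=\sqrt f-\sqrt M$. By (i), for small $d_0$ the minimizer is close to $\mu$ and $|r|_\nu$ is small. The minimizer is then interior, so $r\perp\mathcal N$.

The part of $\sqrt{ff_*}-\sqrt{f'f_*'}$ that is linear in $r$ has squared $L^2(d\Lambda)$ norm $4(\mathsf Lr,r)$. The remaining part is $rr_*-r'r'_*$, whose norm is at most $C|r|_\nu^2$. By \eqref{hell} and \eqref{grad}, $\sqrt{D(f)}\ge c|r|_\nu-C|r|_\nu^2$, which proves (ii).
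\end{proof}

\begin{lemma}\label{lemlog}
For $f>0$, $K\ge1$ and any symmetric measurable set $\mathcal A\subset\R^3\times\R^3$,
\[
\iint_{\mathcal A}|v-v_*|ff_*\Big|\log\frac f{f_*}\Big|\le C\Big\{D(f)+(1+\log K)\iint_{\mathcal A}|v-v_*|ff_*+\frac{N(f)}K\Big\}.
\]
\end{lemma}

\begin{proof}
By symmetry it suffices to integrate over $f\ge f_*$. With $a=ff_*$ and $b=f'f_*'$,
\[
\log\frac f{f_*}=\log\frac ab+\log\frac{f'}{f_*}+\log\frac{f'_*}{f_*}.
\]
Using $b\log(a/b)\le a$ and $\log t\le\log K+t/K$, we obtain
\[
a\log\frac f{f_*}\le(a-b)\log\frac ab+(1+2\log K)a+\frac{ff'+ff'_*}K.
\]
Integrate this against $d\Lambda$, keeping only $\sigma$ in the zone $\Omega=\{|\sigma\cdot(v-v_*)|\le\frac12|v-v_*|\}$, which is half of the sphere. On $\Omega$ we have $|v_*'-v|^2\le3|v'-v|^2$. Hence \eqref{carl} gives
\[
\int_\Omega ff'\,d\Lambda\le6\pi\iint|y-v|f(v)f(y)\,dydv=3N(f).
\]
The term $ff_*'$ obeys the same bound.
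\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $f$ be normalized and write $D=D(f)$. If $D\ge d_0$, Lemma \ref{lemlog} with $\mathcal A=\R^6$ and $K=1$ gives $|\mathcal H(f)|\le CD$. If $D=0$, then $f$ is a Maxwellian and $\mathcal H(f)=0$.

Suppose $0<D<d_0$. Take $M$ from Lemma \ref{lemS}(ii) and put $r=\sqrt f-\sqrt M$. Let $\mathcal A$ be the set of pairs $(v,v_*)$ such that $|r|>\frac12\sqrt M$ at $v$ or at $v_*$. At such a velocity $f+M\le Cr^2$, so
\[
\iint_{\mathcal A}|v-v_*|(ff_*+MM_*)\le C|r|_\nu^2\le CD.
\]
By Lemma \ref{lemlog} with $K=1/D$, the contribution of $\mathcal A$ to $\mathcal H(f)$ is at most $CD\log(1/D)\le C\sqrt D$. By the Cauchy--Schwarz inequality, its contribution to $\mathcal H(M)$ is at most $C\sqrt D$. Outside $\mathcal A$,
\[
\Big|ff_*\log\frac f{f_*}-MM_*\log\frac M{M_*}\Big|\le C(1+|v|^2+|v_*|^2)\big(|r|\sqrt MM_*+|r_*|\sqrt{M_*}M\big).
\]
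Therefore $|\mathcal H(f)-\mathcal H(M)|\le C\sqrt D+C|r|_{L^2}\le C\sqrt D$. Since $\mathcal H(M)=0$, the proof is complete.
\end{proof}

\section{Estimates on arbitrary solutions}\label{sec5}

Let $f$ be any solution of \eqref{NP}. Write $\rho=\rho_f$ and
\[
j=\int|v_1|f\,dv,\qquad q=\frac12\int v_1|v|^2f\,dv,\qquad \Phi=-\int v_1f\log f\,dv,\qquad \CD=\frac{D(f)}\rho.
\]
Since $\int v_1f\,dv=0$, we have
\begin{equation}\label{nulow}
\nu[f]\ge2\pi\rho|v_1|,\qquad\nu[f]\ge\pi j,\qquad N(f)\ge2\pi\rho j.
\end{equation}
For the second inequality, integrate $|v_1-v_{*1}|f_*$ over the half space where $v_{*1}$ and $v_1$ have opposite signs. Define the wall terms and the total entropy production by
\[
I_i=\int|v_1|\Big\{f\log\frac f{\beta_iM_{W^i}}-f+\beta_iM_{W^i}\Big\}\Big|_{s=s_i}dv\ge0,\qquad \Sigma=I_0+I_1+\int_0^\ell\CD\,ds.
\]

\begin{lemma}\label{lemE}
We have $c\le\beta_i\le2$, $c\le j(s_i)\le C$ and $|q|\le C$. Moreover,
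\begin{equation}\label{ent}
\Sigma=q\Big(\frac1{\theta_1}-\frac1{\theta_0}\Big),\qquad \Sigma\le C|\Phi(s)|\quad\text{for all }s\in[0,\ell].
\end{equation}
\end{lemma}

\begin{proof}
From $\int v_1^2f\,dv=1$ we get $\beta_i\le2$. Evaluating $q$ at $s=0$ gives $q\le C$, and evaluating it at $s=\ell$ gives $q\ge-C$. Hence $\int|v_1||v|^2f\,dv\le C$ at both walls. There $1\le j\int|v_1|^3f\,dv$, and $j(s_i)=\beta_i\sqrt{2/(\pi\theta_i)}$ because the mass flux vanishes. The first assertions follow.

We next justify the $H$-theorem, with constants that may depend on $f$ and $\ell$. Since $\nu[f]/\rho\le C\jb v$, formula \eqref{avg} gives $f\ge ce^{-C|v|^2}$ for $|v_1|\ge1$. For $|v_1|\le1$, restrict \eqref{carl} to $y-v$ near $(3,3,0)$ and $z-v$ near $(3,-3,0)$. This gives $Q^+(f,f)\ge ce^{-C|v|^2}$, and \eqref{avg} yields the same lower bound for $f$. Thus $|\log f|\le C\jb v^2$. All the integrals in the $H$-theorem converge absolutely, and $\Phi'=\CD$.

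The integrand of $I_i$ vanishes on $\gamma_i$. So $|v_1|$ may be replaced by $-v_1$ in $I_0$ and by $v_1$ in $I_1$, and we obtain
\[
I_0=\Phi(0)-q/\theta_0,\qquad I_1=q/\theta_1-\Phi(\ell).
\]
This proves the identity in \eqref{ent} and shows that $q/\theta_0\le\Phi(s)\le q/\theta_1$. Both bounds have the sign of $q$. Hence $|\Phi(s)|\ge|q|/\Theta\ge c\Sigma$.
\end{proof}

\begin{proposition}\label{propH}
For every $\ep>0$ and every solution of \eqref{NP},
\begin{gather}
c\le j(s)+\Sigma\le C,\qquad \Sigma\le C\ep,\label{harn}\\
\big|v_1\big(f(s)-f(s')\big)\big|_{L^1}\le C\big(\sqrt{\Sigma|s-s'|}+\Sigma\big).\label{equi}
\end{gather}
\end{proposition}

\begin{proof}
Let $a=ff_*$ and $b=f'f'_*$. Integrate $a\le2b+2(\sqrt a-\sqrt b)^2$ against $|\sigma_1|d\Lambda$. By the invariance of $d\Lambda$,
\[
\int|\sigma_1|b\,d\Lambda=2\pi\iint|v_1-v_{*1}|ff_*\le4\pi\rho j.
\]
Together with \eqref{hell}, this gives
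\begin{equation}\label{Nj}
N(f)/\rho\le C(j+\CD).
\end{equation}
Also $|Q(f,f)|_{L^1}\le\int|a-b|d\Lambda\le2\sqrt{N(f)D(f)}$. The first component of $\mathcal H(f)$ is $-\rho\Phi$. Setting $U=\sqrt{j\CD}+\CD$, we deduce from \eqref{Nj}, \eqref{ent} and Theorem \ref{thm3} that
\begin{equation}\label{two}
|j'|\le|v_1\pa_sf|_{L^1}\le CU,\qquad \Sigma\le CU\qquad\text{for a.e. }s.
\end{equation}
If $\Sigma=0$, then $U=0$ and there is nothing more to prove. Otherwise, since $U^2\le2\CD(j+U)$ and $U\ge c\Sigma$,
\begin{equation}\label{key}
U\le\frac{2\CD j}U+2\CD\le C(j+\Sigma)\frac{\CD}\Sigma.
\end{equation}
Thus $|\pa_s\log(j+\Sigma)|\le C\CD/\Sigma$, and the right side has integral at most $C$. At $s=0$ we have $c\le j+\Sigma\le C$ by Lemma \ref{lemE}. This proves the first part of \eqref{harn}.

Now \eqref{two} and \eqref{key} give $\Sigma\le C\CD/\Sigma$. Integrating over $[0,\ell]$ yields $\Sigma\ell\le C$. Finally, \eqref{equi} follows from \eqref{two}, the bound $j\le C$ and the Cauchy--Schwarz inequality.
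\end{proof}

\begin{proposition}\label{propC}
Let $f_n$ solve \eqref{NP} with Knudsen numbers $\ep_n$ and wall temperatures $\theta_{i,n}\to\theta_i$. Assume that either
\[
{\rm(a)}\ \ \ep_n\to0,\qquad\text{or}\qquad{\rm(b)}\ \ \inf_n\ep_n>0\ \text{ and }\ \theta_0=\theta_1.
\]
Then there is a continuous $W^*:[0,1]\to\mathcal O$ with $W^*(i)=W^i$ such that, along a subsequence, $\beta_{i,n}\to1$ and
\[
\sup_s\big|f_n(s)-M_{W^*(\ep_ns)}\big|_8\to0.
\]
In case {\rm(b)}, $W^*$ is constant.
\end{proposition}

\begin{proof}
In both cases $\Sigma_n\to0$, by \eqref{harn} or \eqref{ent}. So $c_0\le j_n\le C$ for large $n$, with $c_0>0$. We may assume $\beta_{i,n}\to\beta_i^*>0$.

\smallskip\noindent\emph{Step 1: convergence in $L^1(|v_1|dv)$.}
Put $P_n(z)=|v_1|f_n(z/\ep_n)$ for $z\in[0,1]$. Let $\mathcal M$ be the set of functions $|v_1|M_{[\rho,u,\theta]}$ with $u_1=0$. Since $a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$ and $I_i\le\Sigma_n$,
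\[
P_n(i)\to|v_1|\beta_i^*M_{W^i}\quad\text{in }L^1,\qquad i=0,1.
\]
In case (b), \eqref{equi} shows that $P_n(z)\to|v_1|\beta_0^*M_{W^0}$ uniformly in $z$.

In case (a), \eqref{harn} and \eqref{equi} give
\begin{equation}\label{equi2}
|P_n(z)-P_n(z')|_{L^1}\le C|z-z'|^{1/2}+C\ep_n.
\end{equation}
Each unit interval in $s$ contains a point where $\CD\le\Sigma_n$. There $c\le N(f_n)/\rho\le C$ by \eqref{nulow} and \eqref{Nj}, so $D(f_n)/N(f_n)\le C\ep_n$. Apply Lemma \ref{lemS}(i) and undo the normalization. We obtain a Maxwellian $M$ with the same mean velocity $u$ as $f_n$, so that $u_1=0$, and with
\[
\int|v-u||f_n-M|\,dv=o(1)N(f_n)/\rho=o(1)
\]
uniformly. With \eqref{equi2} it follows that $\sup_z\operatorname{dist}_{L^1}(P_n(z),\mathcal M)\to0$.

Consider a sequence in $\mathcal M$ whose $L^1$ norms $\rho\sqrt{2\theta/\pi}$ are bounded above and away from zero. Along a subsequence, either its parameters converge to those of an element of $\mathcal M$, or it tends to zero almost everywhere. The latter happens when $\theta\to0$, $\theta\to\infty$ or $|u|\to\infty$.

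Suppose that $P_n(z)\to P_*\in\mathcal M$ along a subsequence, and that $C|z-z'|^{1/2}<c_0$ in \eqref{equi2}. If the elements of $\mathcal M$ approximating $P_n(z')$ tended to zero almost everywhere, Fatou's lemma would give
\[
\liminf|P_n(z')-P_*|_{L^1}\ge|P_*|_{L^1}\ge c_0,
\]
contrary to \eqref{equi2}. Hence $P_n(z')$ has a further subsequence converging to an element of $\mathcal M$. Starting at $z=0$, we reach any $z\in[0,1]$ in finitely many such steps.

By \eqref{equi2} and the Arzel\`a--Ascoli argument, a subsequence of $P_n$ converges in $L^1$, uniformly in $z$, to a continuous curve in $\mathcal M$. By the above alternative, its parameters are continuous. In both cases we have found a continuous family of Maxwellians $M^*(z)$, with $M^*(i)=\beta_i^*M_{W^i}$, such that $G_n=f_n(s)-M^*(\ep_ns)$ satisfies
\[
\delta_n:=\sup_s|v_1G_n(s)|_{L^1}\to0.
\]

\noindent\emph{Step 2: convergence in $L^1$.}
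Let $\bar f=\int f_n\,dv_2dv_3$ and $\rho_+=\max_s\rho<\infty$. By \eqref{nulow} and Lemma \ref{lemQ}(iii),
\[
\rho v_1\pa_s\bar f+\pi c_0\bar f\le2\pi\rho_+^2.
\]
Hence $\bar f\le C(1+\rho_+^2)$ by \eqref{avg}. Splitting at $|v_1|=t$ gives $|G_n(s)|_{L^1}\le\delta_n/t+Ct(1+\rho_+^2)$, and optimizing in $t$ yields
\[
\sup_s|G_n(s)|_{L^1}\le C\sqrt{\delta_n}\,(1+\rho_+).
\]
Since $\rho_+\le C+\sup_s|G_n(s)|_{L^1}$, we get $\rho_+\le C$ for large $n$. Therefore $\sup_s|G_n(s)|_{L^1}\to0$.

\smallskip\noindent\emph{Step 3: convergence in $|\cdot|_8$.}
Write $M=M^*(\ep_ns)$. The negative part of $G_n$ is at most $M$ and tends to zero in $L^1$. Hence $\nu[f_n]\ge(1-o(1))\nu[M]$ uniformly. Since $Q^+(M,M)=\nu[M]M$, the equation reads
\[
v_1\pa_sf_n=\frac{\nu[f_n]}\rho\,(M+\Xi_n-f_n),\qquad \Xi_n=\frac{K_MG_n+Q^+(G_n,G_n)}{\nu[f_n]}.
\]
Use \eqref{tail} for $|v|\ge R$, \eqref{core} with a small fixed $t$ for $|v|\le R$, and the first bound in Lemma \ref{lemQ}(i). For large $n$ we find
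\[
\|\Xi_n\|_8\le\tfrac45\|G_n\|_8+o(1),
\]
where $o(1)$ does not depend on $\|G_n\|_8$.

By \eqref{avg}, $f_n(s,v)$ is an average of $\beta_{i,n}M_{[1/\theta_{i,n},0,\theta_{i,n}]}(v)$, located at the upstream wall, and of $(M+\Xi_n)(s',v)$. By \eqref{nulow}, the points with $|s'-s|>t$ carry total weight at most $e^{-2\pi t}$. For fixed $t$ and $|s-s'|\le t$, we have $|M^*(\ep_ns')-M^*(\ep_ns)|_8\to0$ uniformly. The wall data converge to $M^*(i)$. Hence
\[
\|G_n\|_8\le\tfrac45\|G_n\|_8+o(1).
\]
As $\|G_n\|_8$ is finite, it tends to zero.

It follows that $\int v_1^2M^*(z)\,dv=1$. Thus $M^*=M_{W^*}$ for a continuous $W^*$, and $\beta_i^*=1$.
\end{proof}

\section{Estimates on microscopic quantities}\label{sec6}

In the first two lemmas $W$ is a constant in a compact subset of $\mathcal O$, and $\mathsf L=\nu-\mathsf K$ is the operator in \eqref{g2}. We consider, for $0\le\lambda\le1$,
\begin{equation}\label{lam}
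v_1\pa_sg+(\nu-\lambda\mathsf K)g=H.
\end{equation}

\begin{lemma}\label{lemI}
Let $g$ solve \eqref{lam} with $\|g\|_8<\infty$. Suppose that its inflow values are bounded by $Bw$, that $|H(s)|_7\le C_0(|g(s)|_{L^2}+B)$, and that
\[
\int|v_1|g(0)^2dv+\int_I|g|_\nu^2\,ds\le B^2
\]
for all intervals $I\subset[0,\ell]$ of length at most one. Then $\|g\|_8\le CB$, with $C$ depending on $C_0$ but not on $\ell$ or $\lambda$.
\end{lemma}

\begin{proof}
The equation gives $|\frac d{ds}\int|v_1|g^2dv|\le C(|g|_\nu^2+B^2)$. Integrate from $0$ if $s\le1$, and average the starting point over $[s-1,s]$ otherwise. This yields $\int|v_1|g(s)^2dv\le CB^2$ for all $s$. Hence, for $0<t<1$,
\[
Z:=\sup_s|g(s)|_{L^2}+B\le Ct^{1/2}\|g\|_8+Ct^{-1/2}B.
\]
By \eqref{avg} and \eqref{grad}, $\|g\|_0\le CZ$ and $\|g\|_{k+1}\le C(\|g\|_k+Z)$ for $0\le k\le7$. Thus $\|g\|_8\le CZ$, and a small $t$ concludes the proof.
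\end{proof}

\begin{lemma}\label{lemF}
Let $\ell\le\ell_0$. If $\|H\|_7\le B$ and the inflow data are bounded by $Bw$, then $v_1\pa_sg+\mathsf Lg=H$ has a unique solution with $\|g\|_8<\infty$, and $\|g\|_8\le C_{\ell_0}B$.
\end{lemma}

\begin{proof}
For $\lambda=0$, \eqref{lam} is solved by \eqref{avg}. By the method of continuity, it suffices to prove the bound for \eqref{lam} uniformly in $\lambda$. Put $Z^2=B^2+B(\int_0^\ell|g|_\nu^2ds)^{1/2}$. Since $\nu-\lambda\mathsf K=(1-\lambda)\nu+\lambda\mathsf L$, the energy identity gives
\[
\int|v_1|g(0)^2dv+\int_0^\ell\big\{|(I-\mathbf P)g|_\nu^2+(1-\lambda)|g|_\nu^2\big\}ds\le CZ^2.
\]
Test \eqref{lam} with $v_1e$, where $e\in\mathcal N$ is a unit vector, and integrate from $0$. This gives $|(v_1^2e,g(s))|\le CZ$ for all $s$. The form $(v_1^2\,\cdot,\cdot)$ is positive definite on $\mathcal N$, so $\int_0^\ell|g|_\nu^2ds\le CZ^2$. Hence $Z\le CB$, and Lemma \ref{lemI} applies.
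\end{proof}

\begin{proposition}\label{propL}
Let $\CK\subset\mathcal O$ be compact and convex. There are $\eta_\CK,\delta,C>0$, independent of $\ell$, with the following property. Let $W:[0,\ell]\to\CK$ satisfy $|W'|\le\delta$, and let $\omega>0$ satisfy $|\omega'|\le\eta_\CK\omega$. Then every solution of \eqref{LP} with $\|h\|_8+\sup|\zeta|<\infty$ obeys
\begin{equation}\label{lin}
\Big\|\frac h\omega\Big\|_8+\sup_s\frac{|\zeta|}\omega+\sum_i\frac{|\al_i|}{\omega(s_i)}\le C\Big\{\Big\|\frac S\omega\Big\|_7+\sum_i\frac{|b_i|_8}{\omega(s_i)}\Big\}.
\end{equation}
Such a solution exists whenever the right side is finite and $S(s)$ is orthogonal to $1,v,|v|^2$.
\end{proposition}

\begin{proof}
\emph{Step 1: constant $W$ and $\omega=1$.}
Let $B=\|S\|_7+|b_0|_8+|b_1|_8$ and $M=M_W$. By Lemma \ref{lemD}, the solution of \eqref{g1} satisfies $\|g_1\|_8\le CB$. The difference $h-g_1$ solves an equation of the form \eqref{g1}, with source $A\chi h-v_1\zeta\cdot\pa_WM_W$ and inflow $\al_i\cdot\Psi_W$. Lemma \ref{lemD} with the Gaussian weight shows that $g_2=(h-g_1)/\sqrt M$ has $\|g_2\|_8<\infty$. It solves \eqref{g2}, and
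\begin{equation}\label{con}
|(v_1\phi\sqrt M,g_2(s))|\le CB,\qquad\phi\in\mathcal P.
\end{equation}
Test \eqref{LP} with $v_1(v_2,v_3,|v|^2)$. The derivative term disappears by the constraints, and $W\mapsto(u_2,u_3,5\theta+|u|^2)$ has an invertible differential. Hence
\begin{equation}\label{zeta}
|\zeta(s)|\le C(|g_2(s)|_{L^2}+B).
\end{equation}

An element of $\mathcal N$ annihilated by all the functionals in \eqref{con} is zero. Indeed, $\phi=1$ removes its odd part in $v_1$, and $\phi\in v_1\{1,v_2,v_3,|v|^2\}$ removes its even part. So \eqref{grad} gives $|g_2|_\nu^2\le C(\mathsf Lg_2,g_2)+CB^2$. Also $|(v_1\zeta\cdot\pa_WM_W/\sqrt M,g_2)|\le C|\zeta|B$ by \eqref{con}. Thus $\CE=(v_1g_2,g_2)$ satisfies
\begin{equation}\label{en}
\CE'+c_1|g_2|_\nu^2\le CB^2
\end{equation}
for some $c_1>0$.

At $s=0$ put $e=\al_0\cdot\Psi_W/\sqrt M$ and $\tau=g_2(0)-e$. The function $e$ is even in $v_1$, and $\tau$ is supported in $v_1<0$. By \eqref{con},
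\begin{gather*}
\CE(0)=-\int|v_1|\tau^2dv+2(v_1e,g_2)\le-\int|v_1|\tau^2dv+C|\al_0|B,\\
c|\al_0|^2\le(v_1^2e,e)=(v_1^2e,g_2-\tau)\le C|\al_0|\Big\{B+\Big(\int|v_1|\tau^2dv\Big)^{1/2}\Big\}.
\end{gather*}
Arguing in the same way at $s=\ell$, we obtain
\begin{equation}\label{bd}
(-1)^{i+1}\CE(s_i)\ge c\Big\{|\al_i|^2+\int|v_1|g_2(s_i)^2dv\Big\}-CB^2,\qquad i=0,1.
\end{equation}
Multiply \eqref{en} by $e^{-c_1|s-s_*|/2}$ with $s_*\in[0,\ell]$, integrate, and use $|\CE|\le|g_2|_\nu^2$ and \eqref{bd}. Since $s_*$ is arbitrary,
\[
|\al|^2+\int|v_1|g_2(0)^2dv+\int_I|g_2|_\nu^2\,ds\le CB^2
\]
for all intervals $I$ of length at most one. Lemma \ref{lemI} and \eqref{zeta} give $\|g_2\|_8+\sup|\zeta|\le CB$. This is \eqref{lin} in the present case.

\smallskip\noindent\emph{Step 2: general $W$ and $\omega$.}
Write $\eta=\eta_\CK$, and let $\mathcal X$ be the left side of \eqref{lin}. Fix $s_*$, and put $W_*=W(s_*)$ and $\vartheta=e^{-2\eta|s-s_*|}/\omega(s_*)$. The triple $(\vartheta h,\vartheta\zeta,\vartheta(s_i)\al_i)$ solves \eqref{LP} with the constant state $W_*$ and the data
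\begin{gather*}
\vartheta S+\vartheta'v_1h+\vartheta(\CL_W-\CL_{W_*})h-\vartheta v_1\zeta\cdot(\pa_WM_W-\pa_WM_{W_*}),\\
\vartheta(s_i)\big\{b_i+\al_i\cdot(\Psi_{W(s_i)}-\Psi_{W_*})\big\}.
\end{gather*}
We have $\vartheta\omega\le e^{-\eta|s-s_*|}$ and $|W-W_*|e^{-\eta|s-s_*|}\le\delta/\eta$. So the terms not containing $S$ or $b_i$ have norm at most $C(\eta+\delta/\eta)\mathcal X$. Apply Step 1, restrict to $|s-s_*|\le1$, and take the supremum over $s_*$. Choosing first $\eta$ and then $\delta$ small gives \eqref{lin}.

\smallskip\noindent\emph{Step 3: existence.}
Let $W$ be constant first. For $\tilde\al\in\R^8$, solve \eqref{g1}, and then solve \eqref{g2} with $\zeta=0$ and $\al=\tilde\al$ by Lemma \ref{lemF}. The function $\tilde h=g_1+\sqrt Mg_2$ satisfies $v_1\pa_s\tilde h-\CL_W\tilde h=S$. Consider the affine map
\[
\R^8\ni\tilde\al\longmapsto\Big(\int v_1\phi\,\tilde h(0)\,dv\Big)_{\phi\in\mathcal P}\in\R^8 .
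\]
At a zero of this map, the five moments with $\phi\in\{1,v,|v|^2\}$ vanish for all $s$, by the assumption on $S$. These five moments also vanish for $\pa_WM_W$. Hence there is a Lipschitz $Z(s)\in\R^3$, with $Z(0)=0$, such that $h=\tilde h-Z\cdot\pa_WM_W$ satisfies all eight constraints. Then \eqref{LP} holds with
\[
\zeta=Z',\qquad\al_0=\tilde\al_0,\qquad\al_1=\tilde\al_1-(0,Z(\ell)).
\]
For $S=0$ and $b_i=0$, \eqref{lin} forces $\zeta=0$ and $\al=0$, so $\tilde\al=0$. The linear part of the map is therefore invertible, and the map has a zero.

For variable $W$, use the method of continuity along $(1-t)W(0)+tW$, $0\le t\le1$. Estimate \eqref{lin} is uniform in $t$, and the terms $\CL_Wh$ and $v_1\zeta\cdot\pa_WM_W$ are always orthogonal to $1,v,|v|^2$.
\end{proof}

\section{Estimates on fluid quantities}\label{sec7}

Let $\CK_0\subset\mathcal O$ be a compact convex neighbourhood of the segment $\{u=0,\ \Theta^{-1}\le\theta\le\Theta\}$. For $\zeta=0$ and $\al=0$, system \eqref{macro} has the solution $(\oW,\overline J)$ given by
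\begin{equation}\label{ref}
u=0,\qquad\sqrt\theta=(1-\ep s)\sqrt{\theta_0}+\ep s\sqrt{\theta_1},\qquad \overline J=\big(0,0,2\kappa_0\ep(\sqrt{\theta_0}-\sqrt{\theta_1})\big).
\end{equation}

\begin{lemma}\label{lemO}
There is $r_0>0$ such that, if $\int_0^\ell|\zeta|ds+|\al|\le r_0$, then \eqref{macro} has exactly one solution $(W,J)$ with $W$ valued in $\mathcal O$. Its values lie in $\CK_0$, and the map $(\zeta,\al)\mapsto(W,J/\ep)$ is Lipschitz from $L^1\times\R^8$ to $L^\infty\times\R^3$, uniformly in $\ep$.
\end{lemma}

\begin{proof}
Put $Z(s)=\int_0^s\zeta$ and $V=W-Z$. The end values $V^i=W^i-\hat\al_i-Z(s_i)$ are prescribed, and $V'=-m(W)J$. Setting $\tau(s)=\int_0^sm/\int_0^\ell m$ and $\lambda=\ell/\int_0^\ell m$, we see that \eqref{macro} is equivalent to
\[
V=V^0+\tau(V^1-V^0),\qquad J=-\ep\lambda(V^1-V^0),
\]
where $\lambda>0$ and $\tau$ solve the scalar problem
\[
\tau'=\ep\lambda\,m\big(V^0+\tau(V^1-V^0)+Z\big),\qquad\tau(0)=0,\quad\tau(\ell)=1.
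\]
For small $r_0$ and $0\le\tau\le1$, the argument of $m$ lies in $\CK_0$. Extend the right side to all $\tau$ by projecting $\tau$ onto $[0,1]$. Then $m$ is Lipschitz and $m_-\le m\le m_+$ with $m_->0$. So $\tau(\ell)=1$ requires $\lambda\in[1/m_+,1/m_-]$, and the end points of this interval give $\tau(\ell)\le1$ and $\tau(\ell)\ge1$.

Compare two solutions of the initial value problem in the variable $z=\ep s\in[0,1]$. Their difference $\Delta$ satisfies
\[
\pa_z\Delta=(\lambda-\tilde\lambda)m+O(1)\Delta+O\Big(\sum_i|V^i-\tilde V^i|+\sup|Z-\tilde Z|\Big).
\]
Hence $\tau$ is Lipschitz in $\lambda$ and in the data, and $\tau(\ell)$ increases in $\lambda$ with slope bounded below. There is thus a unique admissible $\lambda$, and it depends on the data in a Lipschitz way.
\end{proof}

For $\eta>0$, $\ep\le1$ and $X=(h,\zeta,\al)$, define
\[
\omega=\ep+e^{-\eta s}+e^{-\eta(\ell-s)},\qquad \tn X_\eta=\|h/\omega\|_8+\sup_s|\zeta/\omega|+|\al|.
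\]
We have $\ep\le\omega\le3$ and $\int_0^\ell\omega\,ds\le1+2/\eta$. The norm decreases when $\eta$ decreases.

\begin{lemma}\label{lemJ}
In case {\rm(a)} of Proposition \ref{propC}, let $X_n$ be the triple associated with $f_n$ in Section \ref{sec2}. Then there are $\eta,C>0$ such that $\tn{X_n}_\eta\le C\ep_n$ for large $n$ along the subsequence.
\end{lemma}

\begin{proof}
We omit the index $n$. By Proposition \ref{propC} and \eqref{match}, $W(s)-W^*(\ep s)\to0$ uniformly, and $|J|+\|h\|_8+|\al|\to0$. Moreover $\|Q(f,f)\|_7\to0$, so differentiating \eqref{match} gives $\sup|W'|\to0$.

Let $\CK\subset\mathcal O$ be a compact convex neighbourhood of the range of $W^*$, and put $\eta=\eta_\CK$. Apply Proposition \ref{propL} with the weight $\omega_J=|J|+e^{-\eta s}+e^{-\eta(\ell-s)}$. By \eqref{Sb}, Lemma \ref{lemG} and Taylor's formula,
\[
|S|_7\le C\big(|J|^2+|h|_8^2+|J||\zeta|\big),\qquad|b_i|_8\le C\big(|J|+|\al_i|^2\big).
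\]
The terms containing $h$, $\zeta$ or $\al$ are absorbed by the left side of \eqref{lin}. We obtain
\[
|h(s)|_8+|\zeta(s)|\le C|J|\omega_J(s),\qquad|\al|\le C|J|.
\]
Integrating \eqref{macro} now gives
\[
c|J|\ell\le|W(\ell)-W(0)|+\int_0^\ell|\zeta|\,ds\le C+C|J|^2\ell.
\]
Since $J\to0$, we conclude that $|J|\le C\ep$. Then $\omega_J\le C\omega$, and the lemma follows.
\end{proof}

\section{Proof of main theorems}\label{sec8}

\begin{proof}[Proof of Theorem \ref{thm1}]
\emph{Step 1: a contraction.}
Fix any $\eta\in(0,\eta_{\CK_0}]$. Constants in this step may depend on $\eta$. Consider the triples $X=(h,\zeta,\al)$ such that $h$ satisfies the eight constraints in \eqref{LP} and $\tn X_\eta\le r$. For small $r$, Lemma \ref{lemO} defines $(W,J)$, with
\[
\sup|W-\oW|+|J-\overline J|/\ep\le C\tn X_\eta.
\]
With $S,b_i$ given by \eqref{Sb}, set
\begin{align*}
S(X)&=S+(\CL_W-\CL_{\oW})h-v_1\zeta\cdot(\pa_WM_W-\pa_WM_{\oW}),\\
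b_i(X)&=b_i+\al_i\cdot(\Psi_{W(s_i)}-\Psi_{W^i}).
\end{align*}
The function $S(X)$ is orthogonal to $1,v,|v|^2$. For the term containing $\pa_W\oG_W[J]$, this holds because the fluxes of $\oG_W[J]$ do not depend on $W$. Since $|\oW'|\le C\ep$, Proposition \ref{propL} defines $\mathcal TX$ as the solution of \eqref{LP} with coefficient $\oW$ and data $S(X),b_i(X)$. The fixed points of $\mathcal T$ are exactly the solutions of \eqref{macro}--\eqref{Sb} in the ball.

We have $\|S(0)\|_7\le C\ep^2$ and $|b_i(0)|_8\le C\ep$, so $\tn{\mathcal T0}_\eta\le C\ep$. For two triples in the ball, let $\Delta=\tn{X-\tilde X}_\eta$ and $G=\oG_W[J]+h$. Lemmas \ref{lemO} and \ref{lemG} give
\[
|W-\tilde W|\le C\Delta,\quad|J-\tilde J|\le C\ep\Delta,\quad|G|_8+|\tilde G|_8\le C(\ep+r\omega),\quad|G-\tilde G|_8\le C\omega\Delta.
\]
By \eqref{Rlip}, the terms $\mathcal R$ differ by at most $C(\ep+r)\omega\Delta$ in $|\cdot|_7$. The terms containing $\pa_W\oG$ differ by at most $C\ep\omega\Delta$, and the last two terms of $S(X)$ by at most $Cr\omega\Delta$. The boundary data differ by at most $C(\ep+r)\Delta$. Hence
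\[
\tn{\mathcal TX-\mathcal T\tilde X}_\eta\le C(\ep+r)\tn{X-\tilde X}_\eta.
\]
So there are $r_\eta,\ep_\eta>0$ such that, for $\ep\le\ep_\eta$, the map $\mathcal T$ has exactly one fixed point in the ball of radius $r_\eta$. Its norm is at most $C\ep$.

\smallskip\noindent\emph{Step 2: existence and the estimates.}
Take $\eta=\eta_{\CK_0}$ and denote the fixed point by $X^\ep$. Formula \eqref{dec} defines a function $f^\ep$ satisfying \eqref{NP}, with
\begin{equation}\label{fin}
\|f^\ep-M_{\oW}\|_8\le C\ep,\qquad|J-\overline J|\le C\ep^2,\qquad|\beta_i-1|\le C\ep.
\end{equation}
We check that $f=f^\ep$ is nonnegative. Let $f_\pm$ be its positive and negative parts, and write $M=M_{\oW}$. Take $R$ from \eqref{tail}. For small $\ep$ we have $f>0$ on $|v|\le R$. For $|v|\ge R$, the bound $f_+\le M+C\ep w$ gives
\[
Q^+(f,f)\ge-2Q^+(f_+,f_-)\ge-\big(\tfrac34+C\ep\big)\|f_-\|_8\,\nu[M]w.
\]
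Also $\nu[f]\ge(1-C\ep)\nu[M]$, and the inflow values are positive. So \eqref{avg} yields $\|f_-\|_8\le\frac45\|f_-\|_8$, and $f_-=0$.

Put $t(z)=(1-z)\sqrt{\theta_0}+z\sqrt{\theta_1}$. By \eqref{back}, \eqref{ref} and \eqref{fin},
\[
p=\int_0^1t^2dz+O(\ep)=\bar p+O(\ep),\qquad x=\frac1{\bar p}\int_0^{\ep s}t^2dz+O(\ep).
\]
By \eqref{profile}, $\bar\theta(\bar p^{-1}\int_0^zt^2)=t(z)^2$. So $F=pf^\ep$ satisfies the first estimate in \eqref{mainest}. Its energy flux is
\[
pJ_3=2\kappa_0\ep\bar p\big(\sqrt{\theta_0}-\sqrt{\theta_1}\big)+O(\ep^2)=\tfrac23\kappa_0\ep\big(\theta_0^{3/2}-\theta_1^{3/2}\big)+O(\ep^2),
\]
which is the second estimate.

\smallskip\noindent\emph{Step 3: uniqueness.}
Suppose that no $\ep_0$ has the uniqueness property. Then there are $\ep_n\to0$, convergent wall temperatures in $[\Theta^{-1},\Theta]$, and solutions $f_n\ne f^{\ep_n}$ of \eqref{NP}. By Proposition \ref{propC} and Lemma \ref{lemJ}, along a subsequence $\tn{X_n}_\eta\le C\ep_n$ for some fixed $\eta$. We may take $\eta\le\eta_{\CK_0}$, and then also $\tn{X^{\ep_n}}_\eta\le C\ep_n$.

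For large $n$ both triples lie in the ball of radius $r_\eta$ and are fixed points of $\mathcal T$. Hence they coincide, and so do the corresponding $(W,J)$ by Lemma \ref{lemO}. Thus $f_n=f^{\ep_n}$, a contradiction.

Finally, rotations about the $v_1$ axis preserve \eqref{BE} and \eqref{BC}. The unique solution is invariant under them, so its bulk velocity vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The scaling $F\mapsto a^3F(x,av)$ leaves \eqref{BE} unchanged and divides both wall temperatures by $a^2$. So we may assume $\theta_0=1$. By Theorem \ref{thm1} with $\Theta=2$, only $\ep\ge\ep_0$ has to be considered.

If the assertion fails, there are $\theta_{1,n}\to1$, $\ep_n\ge\ep_0$, and pairs of distinct solutions $f_n,\tilde f_n$ of \eqref{NP}. By Proposition \ref{propC}(b), along a subsequence both converge to $\mu$ in $\|\cdot\|_8$. Their difference $h$ satisfies
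\[
v_1\pa_sh-L_\mu h=S,\qquad\int v_1h\,dv=\int v_1^2h\,dv=0,\qquad h(s_i)=a_i\mu+b_i\ \text{ on }\gamma_i.
\]
Here $a_i=\beta_i-\tilde\beta_i=O(\|h\|_8)$ and $b_i=a_i(M_{W^i}-\mu)$. By \eqref{Rlip},
\[
B:=\|S\|_7+|b_0|_8+|b_1|_8=o(1)\|h\|_8.
\]
Split $h=g_1+\sqrt\mu g_2$ as in \eqref{g1} and \eqref{g2}, with $\zeta=0$ and $\al_i=(a_i,0)$. Since $\ell\le1/\ep_0$, Lemmas \ref{lemD} and \ref{lemF} give
\[
\|g_1\|_8\le CB,\qquad\|g_2\|_8\le C(B+|\al|).
\]
The energy identity for $g_2$ then yields $\CE(\ell)-\CE(0)\le CB(B+|\al|)$.

For inflow values proportional to $\sqrt\mu$, the proof of \eqref{bd} uses \eqref{con} only for $\phi=1$ and $\phi=v_1$, and these two cases hold here. Thus $c|\al|^2\le CB(B+|\al|)$, and $|\al|\le CB$. We conclude that $\|h\|_8\le CB=o(1)\|h\|_8$. So $h=0$ for large $n$, a contradiction.
\end{proof}

\end{document}
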